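\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\bH}{\mathbf H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\norm}[1]{\left\|#1\right\|}
\title[Test problems for unconditional bases]{Kaplansky's test problems for unconditional bases and weighted shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B03, 46B15; Secondary 46B42, 47A53, 47B37}
\keywords{Kaplansky's test problems, Schroeder--Bernstein problem, unconditional basis, similarity, weighted shifts}
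\begin{document}
\begin{abstract}
We construct a superreflexive Banach space with an unconditional basis which is isomorphic to its cube but not to its square. The existence of such a space was conjectured by Gowers and Maurey. It gives negative answers to the Schroeder--Bernstein problem and to Kaplansky's second test problem for spaces with unconditional bases, although both problems have affirmative answers for the bases themselves. More generally, every abelian group of cardinality at most the continuum is realised by direct sums of pairwise nonisomorphic spaces of this kind. The same groups are realised, up to similarity, by orthogonal sums of subnormal weighted shifts. The proofs rest on a torsion invariant for finite families of diagonal Hilbert norms.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Banach spaces in this paper may be real or complex. We write $X\cong Y$ when $X$ and $Y$ are linearly homeomorphic, and $X^q$ for the direct sum of $q$ copies of $X$. A basis is $1$-unconditional if every diagonal operator with entries of modulus at most one is a contraction. For operators on complex Hilbert spaces, $A\sim B$ means that $A$ and $B$ are similar.

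Kaplansky \cite{Kaplansky} proposed that a structure theory for direct sums be tested on a few elementary questions. The first is whether two objects must be isomorphic when each is a direct summand of the other. The second is whether two objects with isomorphic squares are isomorphic. An object isomorphic to its cube but not to its square gives a counterexample to both. For unitary equivalence of operators, both answers are affirmative \cite{KS}. For similarity, the second question was studied in \cite{MRTZ} and recently answered by Aouichaoui \cite{Ao}, who found two operators whose $q$-fold sums are similar precisely for even $q$.

For Banach spaces, the first question is the Schroeder--Bernstein problem; see \cite{Casazza}. Gowers \cite{Go96} gave a counterexample, and Gowers and Maurey \cite{GM} constructed a space isomorphic to its cube but not to its square. Ferenczi and Galego \cite{FG} obtained continuum many nonisomorphic separable spaces complemented in one another. Koszmider \cite{Koszmider} gave a counterexample among nonseparable spaces $C(K)$.

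These results do not treat objects that split unconditionally into the simplest pieces, which is the case in which one most expects a structure theory. For direct sums of torsion-free abelian groups of rank one, both answers are affirmative by a theorem of Baer; see \cite{Fuchs}. The corresponding Banach spaces are those with an unconditional basis. Gowers and Maurey suggested, in the closing remarks of the preprint version of \cite{GM}, that the implication
\begin{equation}\label{eq:question}
X\cong X^3\quad\Longrightarrow\quad X\cong X^2
\end{equation}
should fail for some space with an unconditional basis. They noted that this would be the first solution of the Schroeder--Bernstein problem by such spaces. Ferenczi and Galego \cite[\S1.1]{FG} list the problem as one of two important open questions in the subject, even when only one of the two spaces is required to have an unconditional basis. Affirmative results under additional hypotheses appear in \cite{Kalton,FG}.

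The difficulty is that the bases themselves pass both tests. Two unconditional bases, each permutatively equivalent to a subsequence of the other, are permutatively equivalent. This was proved by W\'ojtowicz \cite{Wojtowicz} and Wojtaszczyk \cite{Wojtaszczyk}. Albiac and Ansorena \cite{AA} proved that squares of unconditional bases also cancel. In particular, if an isomorphism $X\cong X^3$ only rearranges an unconditional basis, then $X\cong X^2$. A counterexample to \eqref{eq:question} therefore needs an isomorphism which cannot be replaced by any rearrangement, and an invariant which survives the presence of all diagonal operators.

We construct such a counterexample, with any prescribed period.

\begin{theorem}\label{thm:cube}
For every integer $k\ge2$, there is a superreflexive Banach space $X$ with a $1$-unconditional basis such that
\[
X^m\cong X^n\quad\Longleftrightarrow\quad m\equiv n\pmod k
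\qquad(m,n\ge1).
\]
\end{theorem}

For $k=2$, put $Y=X^2$. Both $X$ and $Y$ have unconditional bases, each is isomorphic to a complemented subspace of the other, and $X^q\cong Y^q$ exactly when $q$ is even. Theorem~\ref{thm:cube} is the cyclic case of the next result.

\begin{theorem}\label{thm:groups}
Let $G$ be an abelian group of cardinality at most $2^{\aleph_0}$. There are pairwise nonisomorphic superreflexive Banach spaces $X_g$, $g\in G$, with $1$-unconditional bases, such that
\[
X_g\oplus X_{g'}\cong X_{g+g'}\qquad(g,g'\in G).
\]
\end{theorem}

The cardinality bound is optimal, since there are only $2^{\aleph_0}$ separable Banach spaces up to isomorphism. The bases cannot be made symmetric, since a space with a symmetric basis is isomorphic to its square.

For operators, the analogue of an unconditional basis is a bounded maximal abelian family of idempotents in the commutant. This is property~$(J)$, under which Jiang, Ma, Shi, and Zhang proved cancellation in von Neumann algebras of type~$\mathrm I_n$; see the account in \cite[\S1]{Ao}. Our construction shows that this hypothesis does not restore cancellation on an infinite-dimensional Hilbert space.

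\begin{theorem}\label{thm:shifts}
Let $G$ be as in Theorem~\ref{thm:groups}. There are pairwise nonsimilar operators $T_g$, $g\in G$, such that
\[
T_g\oplus T_{g'}\sim T_{g+g'}\qquad(g,g'\in G),
\]
and each $T_g$ is a countable orthogonal sum of subnormal scalar unilateral weighted shifts with weights in $[1/2,1]$. The commutant of each $T_g$ contains a maximal abelian family of idempotents consisting of orthogonal projections.
\end{theorem}

We take the general plan from \cite{Ao}. One first finds pieces for which the desired isomorphisms have uniformly bounded norms, while the unwanted ones have large norms. The pieces are then combined so that an isomorphism of the sums yields uniformly bounded isomorphisms of the pieces. The pieces in \cite{Ao} are quotients of Sobolev spaces, and the obstruction comes from the Borsuk--Ulam theorem. Here all the norms on a piece must be diagonal in one basis, so we need different pieces and a different obstruction.

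Our pieces are copies of $\ell_2$ with finitely many weights. The basis vectors are labelled by points of a finite product, and the weights record the individual coordinates of the labels. An isomorphism that is well bounded for every weight has a Fredholm index at each label, and a combination of these indices gives an invariant in a finite cyclic group. Isomorphisms are built from normalised sums of anticommuting matrices. Such a sum moves every label, but its commutator with each single coordinate is small. It is the signed adjacency matrix of the cube used, for another purpose, by Huang \cite{Huang}. The use of an index to distinguish a space from its square goes back to \cite{GM}.

To combine the pieces, we use sequence spaces defined by a variant of the coding of Maurey and Rosenthal \cite{MR}. Taking the diagonal of an operator is then asymptotically multiplicative, in the spirit of the analysis in \cite[\S5.1]{GM} of Gowers's space \cite{Go94}. Different weights are detected by averages of different lengths, as in Schlumprecht's distortion argument \cite{Schlumprecht}. The norms are given by explicit formulas, and no result of these four papers is used in the proofs.

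In Section~\ref{sec:systems} we construct the weighted Hilbert spaces and their invariant. Section~\ref{sec:sequence} contains three estimates for the sequence spaces. Theorems~\ref{thm:cube} and~\ref{thm:groups} are proved in Section~\ref{sec:banach}, and Theorem~\ref{thm:shifts} in Section~\ref{sec:shifts}.

\section{Weighted Hilbert spaces and a torsion invariant}\label{sec:systems}

Let $R$ be a finite nonempty set. A \emph{system} over $R$ is a Hilbert space $H=\ell_2(I)$, with $I$ countably infinite, together with weights $w_r:I\to(0,\infty)$, $r\in R$, each bounded and bounded away from zero. We write $|\xi|$ for the usual norm of $\xi\in H$, and put $|\xi|_r=|w_r\xi|$. The direct sum of two systems over $R$ is formed on the disjoint union of their index sets.

For an operator $A:H\to H'$ between systems over $R$, let $\norm A$ be its usual norm, and set
\[
\norm A_R=\max_{r\in R}\,\sup\{|A\xi|_r:|\xi|_r\le1\}.
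\]
We write $H\approx_LH'$ if there is an invertible $A:H\to H'$ with $\norm A_R\le L$ and $\norm{A^{-1}}_R\le L$. The constants multiply under composition. Any two systems over $R$ satisfy $H\approx_LH'$ for some $L$, so only the size of $L$ is at issue.

\begin{theorem}\label{thm:systems}
For every integer $k\ge2$ and every $L\ge1$, there are a finite set $R$ and systems $H_s$, $s\in\ZZ/k\ZZ$, over $R$ such that, for all $s,t$,
\[
H_s\oplus H_t\approx_{48}H_{s+t},
\qquad\text{and}\qquad
H_s\approx_LH_t\ \Longrightarrow\ s=t.
\]
\end{theorem}

\subsection{Labels and weights}

Fix $k$ and $L$, choose an integer $d\ge4L^4$, and put
\[
\Omega=(\ZZ/k\ZZ)^d,\qquad M=k^d,\qquad
Q=(\ZZ/M\ZZ)^\Omega,\qquad \Lambda=4L^2|Q|^2.
\]
A point $x\in Q$ has $M$ coordinates $x_a$, $a\in\Omega$, and $4\le d\le M$. Define
\[
h(x)=\sum_{a\in\Omega}x_a\in\ZZ/M\ZZ,
\qquad Q_0=\{x\in Q:h(x)=0\}.
\]
For $\mu\in\ZZ^Q$, let
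\[
\langle\mu,h\rangle=\sum_{x\in Q}\mu(x)h(x)\in\ZZ/M\ZZ.
\]
Interchanging the sums gives
\begin{equation}\label{eq:moment}
\langle\mu,h\rangle=\sum_{a\in\Omega}\ \sum_{b\in\ZZ/M\ZZ}
\Bigl(\sum_{x:\,x_a=b}\mu(x)\Bigr)b.
\end{equation}

A \emph{labelled set} is a set with a map to $Q$. On the $\ell_2$ space of any labelled set, $P_x$ denotes the coordinate projection onto the elements with label $x$, and
\[
P_{a,b}=\sum_{x:\,x_a=b}P_x.
\]
For nonnegative $\mu\in\ZZ^Q$, let $E(\mu)$ be the $\ell_2$ space of a finite labelled set with $\mu(x)$ elements of each label $x$. We identify $E(\mu)\oplus E(\nu)$ with $E(\mu+\nu)$. Put
\[
H(\mu)=E(\mu)\oplus\ell_2(Q_0\times\NN),
\]
where $\NN=\{1,2,\ldots\}$ and $(y,j)$ has label $y$. We call $\{y\}\times\NN$ the \emph{ray} at $y$.

Let $c$ be a positive integer, to be chosen at the end of the section. We make $H(\mu)$ a system by means of the following weights, indexed by a set $R$ that does not depend on $\mu$.
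\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*,itemsep=3pt]
\item The constant weight $1$.
\item For each $a$ and $b$, the weight $v_{a,b}$ and its reciprocal. Here $v_{a,b}=\sqrt d$ on the elements whose label $x$ satisfies $x_a=b$, and $v_{a,b}=1$ elsewhere.
\item For each $y\in Q_0$, the weight $u_y$, which is $1$ off the ray at $y$ and satisfies
\[
u_y(y,j)=\min\bigl\{\Lambda,\max\{1,j/c\}\bigr\}.
\]
\end{enumerate}

\subsection{The invariant}

The weights in (c) produce an index at each label. The weights in (b) impose linear relations on these indices.

\begin{proposition}\label{prop:invariant}
For every choice of $c$, if $H(\mu)\approx_LH(\nu)$, then $\langle\mu,h\rangle=\langle\nu,h\rangle$.
\end{proposition}

\begin{proof}
Let $A:H(\mu)\to H(\nu)$ satisfy $\norm A_R,\norm{A^{-1}}_R\le L$, and put $D=\sum_xP_xAP_x$. For $y\in Q_0$, let $P_y'$ be the projection onto the elements $(y,j)$ of the ray with $j\ge c\Lambda$. Then $P_y-P_y'$ has finite rank. If $x\ne y$ and $\xi=P_x\xi$, then
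\[
\Lambda|P_y'A\xi|\le|u_yA\xi|\le L|u_y\xi|=L|\xi|.
\]
For $y\notin Q_0$, the projection $P_y$ itself has finite rank. Summing over the pairs $x\ne y$, we obtain
\begin{equation}\label{eq:essential}
A-D=F+N,\qquad F\text{ of finite rank},\qquad
\norm N\le\frac{|Q|^2L}{\Lambda}=\frac1{4L}.
\end{equation}

Now let $P=P_{a,b}$. The bounds for $v_{a,b}$ and its reciprocal show that $PA(1-P)$ and $(1-P)AP$ have norm at most $L/\sqrt d\le1/(2L)$. These two operators have orthogonal ranges and orthogonal initial spaces, so their sum satisfies the same bound. Since $\norm{A^{-1}}\le L$, the operator $PAP+(1-P)A(1-P)$ is invertible, with inverse of norm at most $2L$. Hence $PAP:PH(\mu)\to PH(\nu)$ is invertible, with the same bound on its inverse. By \eqref{eq:essential}, $PDP$ is Fredholm of index zero between these spaces.

The operator $PDP$ is the finite direct sum of the maps
\[
P_xAP_x:P_xH(\mu)\longrightarrow P_xH(\nu)\qquad(x_a=b).
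\]
Thus each of these maps is Fredholm. If $\phi(x)$ denotes its index, then
\[
\sum_{x:\,x_a=b}\phi(x)=0\qquad\text{for all }a,b.
\]
By \eqref{eq:moment}, $\langle\phi,h\rangle=0$. For $x\notin Q_0$, the two spaces are finite-dimensional and $\phi(x)=\mu(x)-\nu(x)$. For $x\in Q_0$, we have $h(x)=0$. Therefore $\langle\mu-\nu,h\rangle=\langle\phi,h\rangle=0$.
\end{proof}

\subsection{An element of finite order}

For $\mu\in\ZZ^Q$, $S\subset\Omega$, and $x\in Q$, we call the integer
\[
\sum\{\mu(y):y_a=x_a\text{ for all }a\in S\}
\]
a \emph{marginal} of $\mu$ of order $|S|$. Let $\cB$ be the group of those $\mu$ whose marginals of order less than $d$ all vanish. Let $\cN$ be the sum of $\cB$ and the group of integer functions supported in $Q_0$. By \eqref{eq:moment}, the map $\langle\,\cdot\,,h\rangle$ vanishes on $\cN$.

For $T\subset\Omega$, let $x^T$ be obtained from $x$ by setting the coordinates in $T$ equal to zero. A \emph{box} is a function of the form
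\begin{equation}\label{eq:box}
\sum_{T\subset S}(-1)^{|T|}\delta_{x^T},
\qquad\text{where }|S|=d\text{ and }x_a\ne0\text{ for }a\in S.
\end{equation}

\begin{lemma}\label{lem:marginals}
The group $\cB$ is generated by the boxes. If all marginals of $\theta\in\ZZ^Q$ of order less than $d$ are divisible by $k$, then $\theta-k\mu\in\cB$ for some $\mu\in\ZZ^Q$.
\end{lemma}

\begin{proof}
A marginal of order less than $d$ ignores some $a\in S$, and the terms of \eqref{eq:box} indexed by $T$ and $T\triangle\{a\}$ cancel in it. Thus boxes belong to $\cB$.

The functions $\varepsilon_0=\delta_0$ and $\varepsilon_b=\delta_b-\delta_0$, $b\ne0$, form a basis of the group of integer functions on $\ZZ/M\ZZ$. The dual basis consists of the total sum and the evaluations at $b\ne0$. Consequently, the products $\varepsilon_x=\bigotimes_a\varepsilon_{x_a}$, $x\in Q$, form a basis of $\ZZ^Q$. The coefficient of $\varepsilon_x$ in a function is its marginal at $x$ on the set $\{a:x_a\ne0\}$. If this set has at least $d$ elements, we keep $d$ of the corresponding factors and expand the others, which writes $\varepsilon_x$ as a signed sum of boxes. The coefficients of the remaining $\varepsilon_x$ are marginals of order less than $d$. Both assertions follow.
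\end{proof}

We apply the lemma to a function supported in $Q_0$, obtained from the characters of $\Omega$.

\begin{proposition}\label{prop:torsion}
There is a nonnegative $\mu\in\ZZ^Q$ such that $k\mu\in\cN$ and $\langle\mu,h\rangle=M/k$.
\end{proposition}

\begin{proof}
Let $\zeta$ be a primitive $k$th root of unity. The group $\ZZ[\zeta]$ has a basis containing $1$, so there is an additive map $\lambda:\ZZ[\zeta]\to\ZZ$ with $\lambda(1)=1$. For $a,\omega\in\Omega$, put $f_a(\omega)=\lambda(\zeta^{a\cdot\omega})$. Orthogonality of characters gives
\begin{equation}\label{eq:characters}
\sum_{a\in\Omega}f_a(\omega)=
\begin{cases}M,&\omega=0,\\0,&\omega\ne0.\end{cases}
\end{equation}
Hence $y(\omega)=(f_a(\omega)\bmod M)_{a\in\Omega}$ belongs to $Q_0$. Set $\theta=\sum_\omega\delta_{y(\omega)}$.

Suppose that $S\subset\Omega$ and $|S|<d$. The order of the image of the homomorphism $\omega\mapsto(a\cdot\omega)_{a\in S}$ divides $k^{d-1}$, so the order of its kernel is divisible by $k$. The functions $f_a$, $a\in S$, are constant on the cosets of this kernel. Therefore all marginals of $\theta$ of order less than $d$ are divisible by $k$. The same argument shows that $k$ divides
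\[
n_{a,t}=|\{\omega:f_a(\omega)=t\}|\qquad(a\in\Omega,\ t\in\ZZ).
\]

Lemma~\ref{lem:marginals} gives $\mu_0$ with $\theta-k\mu_0\in\cB$. In particular, $k\mu_0\in\cN$. The marginal of $\mu_0$ on $\{x:x_a=b\}$ is the sum of the integers $n_{a,t}/k$ over $t\equiv b\pmod M$. By \eqref{eq:moment} and \eqref{eq:characters}, $\langle\mu_0,h\rangle$ is the residue class of
\[
\sum_{a,t}\frac{n_{a,t}}k\,t=\frac1k\sum_{a,\omega}f_a(\omega)=\frac Mk.
\]

Finally, $1_Q$ and $M1_{Q_0}$ have the same marginals of every order less than $M$. Thus $1_Q\in\cN$, and we may take $\mu=\mu_0+n1_Q$ for a large integer $n$.
\end{proof}

\subsection{Isomorphisms with uniform bounds}

For an operator $U$ between $\ell_2$ spaces of labelled sets, put
\[
\kappa(U)=\sqrt d\,\max_{a,b}\norm{P_{a,b}U-UP_{a,b}}.
\]
This is a seminorm with $\kappa(U^*)=\kappa(U)$, and its value on a direct sum is the maximum of its values on the summands. For contractions, $\kappa(UV)\le\kappa(U)+\kappa(V)$. All matrices constructed below have real entries.

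\begin{lemma}\label{lem:unitary}
Let $\mu,\nu\ge0$ and $\mu-\nu\in\cB$. There are $\rho\ge0$ supported in $Q_0$ and a unitary $U:E(\mu+\rho)\to E(\nu+\rho)$ with $\kappa(U)\le5$.
\end{lemma}

We first add a common summand with arbitrary labels, and then move that summand into $Q_0$.

\begin{proof}
Consider the box \eqref{eq:box}. Order $S$, and take orthonormal vectors $e_T$, $T\subset S$, with labels $x^T$. The operators
\[
\gamma_ae_T=(-1)^{|\{a'\in T:\,a'<a\}|}e_{T\triangle\{a\}}
\qquad(a\in S)
\]
are anticommuting self-adjoint unitaries. Hence $\Gamma=d^{-1/2}\sum_{a\in S}\gamma_a$ is unitary. It maps the span of the $e_T$ with $|T|$ even onto the span of those with $|T|$ odd. The projection $P_{a,b}$ commutes with $\gamma_{a'}$ whenever $a'\ne a$, and the commutator of an orthogonal projection with a contraction has norm at most one. Thus $\kappa(\Gamma)\le1$.

By Lemma~\ref{lem:marginals}, $\mu-\nu$ is a signed sum of boxes. Taking direct sums, we obtain $\alpha,\alpha'\ge0$ with $\mu-\nu=\alpha-\alpha'$ and a unitary from $E(\alpha)$ onto $E(\alpha')$ with $\kappa\le1$. Since $\mu+\alpha'=\nu+\alpha$, adjoining the identity of $E(\mu)$ gives a unitary
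\[
V:E(\mu)\oplus E(\alpha)\longrightarrow E(\nu)\oplus E(\alpha),
\qquad\kappa(V)\le1.
\]

For each basis vector $e_i$ of $E(\alpha)$, with label $x$, and each $a\in\Omega$, take a new basis vector $e_{i,a}$. Its label is obtained from $x$ by subtracting $h(x)$ from the coordinate $x_a$, so it lies in $Q_0$. The new vectors span a space $E(\rho)$ with $\rho$ supported in $Q_0$. Define an isometry $W:E(\alpha)\to E(\rho)$ by
\[
We_i=M^{-1/2}\sum_{a\in\Omega}e_{i,a}.
\]
The vector $(P_{a,b}W-WP_{a,b})e_i$ is $0$ or $\pm M^{-1/2}e_{i,a}$. Therefore $\kappa(W)\le\sqrt{d/M}\le1$. The operator
\[
U=(1\oplus W)V(1\oplus W^*)+\bigl(0\oplus(1-WW^*)\bigr)
\]
is a unitary from $E(\mu)\oplus E(\rho)$ onto $E(\nu)\oplus E(\rho)$, and $\kappa(U)\le3+2$.
\end{proof}

The rays absorb the additional summand.

\begin{proposition}\label{prop:isomorphisms}
Let $\mu,\nu\ge0$. Then $H(\mu)\oplus H(\nu)\approx_2H(\mu+\nu)$ for every $c$. If $\mu-\nu\in\cN$, then $H(\mu)\approx_{24}H(\nu)$ for all sufficiently large $c$.
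\end{proposition}

\begin{proof}
Merge the two rays at $y$ by the maps $j\mapsto2j-1$ and $j\mapsto2j$. This preserves labels and changes each $u_y$ by a factor between $1$ and $2$, which proves the first assertion.

Suppose that $\rho$ is supported in $Q_0$ and $0\le\rho\le c$. Move $\rho(y)$ elements with label $y$ from the finite part to the first $\rho(y)$ places of the ray at $y$, and translate that ray by $\rho(y)$. Again labels are preserved and $u_y$ changes by a factor between $1$ and $2$. Hence
\begin{equation}\label{eq:absorb}
H(\mu+\rho)\approx_2H(\mu).
\end{equation}

Now assume that $\mu-\nu\in\cN$. After adding nonnegative functions supported in $Q_0$ to $\mu$ and $\nu$, their difference lies in $\cB$. Lemma~\ref{lem:unitary} therefore gives $\rho_1,\rho_2\ge0$, supported in $Q_0$ and independent of $c$, and a unitary $U:E(\mu+\rho_1)\to E(\nu+\rho_2)$ with $\kappa(U)\le5$. Extend $U$ by the identity on the rays. The extension is isometric for the weights $1$ and $u_y$. For $v=v_{a,b}=1+(\sqrt d-1)P_{a,b}$, we have $\norm{vU-Uv}\le5$ and $\norm{v^{-1}}\le1$, so
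\[
\norm{vUv^{-1}}\le6,\qquad\norm{v^{-1}Uv}\le6.
\]
The same holds for $U^{-1}=U^*$. Thus $H(\mu+\rho_1)\approx_6H(\nu+\rho_2)$. When $c$ exceeds all values of $\rho_1$ and $\rho_2$, two applications of \eqref{eq:absorb} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:systems}]
Take $\mu$ from Proposition~\ref{prop:torsion}, and put $H_s=H(s\mu)$ for $0\le s<k$. Since $k\mu\in\cN$, Proposition~\ref{prop:isomorphisms} allows us to choose $c$ so that $H((s+k)\mu)\approx_{24}H(s\mu)$ for these finitely many $s$. The first assertion of that proposition then gives $H_s\oplus H_t\approx_{48}H_{s+t}$, with addition modulo $k$. The values $\langle s\mu,h\rangle=sM/k$ are distinct, so Proposition~\ref{prop:invariant} gives the remaining assertion.
\end{proof}

\section{Three estimates for sequence spaces}\label{sec:sequence}

This section concerns scalar sequences and is independent of Section~\ref{sec:systems}.

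\subsection{The norms}

Put $m_j=4^{j^2}$. Partition $\NN$ into infinite sets $J_1,J_2,\ldots$. Choose finite sets $C_j\subset\NN$ so that, for every $r$, each finite subset of $\NN$ equals $C_j$ for infinitely many $j\in J_r$.

A \emph{cell} of scale $j$ is a pair $(E,j)$ with $E\subset\NN$ and $|E|\le m_j^8$. The \emph{value} of a sequence $z$ on this cell is $m_j^{-1}\norm{1_Ez}_{4/3}$. A \emph{chain} is a finite sequence of cells $(E_1,j_1),\ldots,(E_t,j_t)$ such that
\[
j_i<j_{i'}\quad\text{and}\quad E_i\subset C_{j_{i'}}
\qquad\text{whenever }i<i'.
\]
For nonempty $J\subset\NN$ and finitely supported $z$, define
\begin{equation}\label{eq:norm}
\norm z_J=\sup\Biggl(\sum_l\Bigl(\sum_{(E,j)\in\mathcal C_l}
m_j^{-2}\norm{1_Ez}_{4/3}^2\Bigr)^2\Biggr)^{1/4}.
\end{equation}
The supremum is over finite families of chains $(\mathcal C_l)$ in which all scales belong to $J$ and all the sets $E$ are pairwise disjoint. Thus we take the $\ell_4(\ell_2)$ norm of the array of values. Let $Z_J$ be the completion. The unit vectors $e_n$ form a $1$-unconditional basis of $Z_J$, and they all have the same norm.

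Write $[z]_j=\norm z_{\{j\}}$. The norm \eqref{eq:norm} increases with $J$, and splitting an array according to scales gives
\begin{equation}\label{eq:scales}
\sup_{j\in J}\,[z]_j\le\norm z_J\le\sum_{j\in J}[z]_j.
\end{equation}
For disjointly supported $z^1,\ldots,z^N$, we have
\begin{equation}\label{eq:lattice}
\Bigl(\sum_i\norm{z^i}_J^4\Bigr)^{1/4}
\le\Bigl\|\sum_iz^i\Bigr\|_J
\le\Bigl(\sum_i\norm{z^i}_J^{4/3}\Bigr)^{3/4}.
\end{equation}
For the first inequality, note that shrinking the sets in a chain leaves a chain. We may therefore estimate each $z^i$ by a family contained in its support, and take the union of these families. The second inequality is Minkowski's inequality in $\ell_3(\ell_{3/2})$, applied to the values raised to the power $4/3$.

We shall also use
\begin{align}
[z]_j&\le\min\bigl\{m_j^{-1}\norm z_{4/3},\ m_j^3\norm z_4\bigr\},\label{eq:upper}\\
\norm z_4&\le m_j^2\norm z_\infty+m_j^{-3}[z]_j.\label{eq:lower}
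\end{align}
Inequality \eqref{eq:upper} follows from disjointness and from H\"older's inequality $\norm{1_Ez}_{4/3}\le m_j^4\norm{1_Ez}_4$. For \eqref{eq:lower}, list the coordinates of $z$ by decreasing modulus and divide them into consecutive sets $B_1,B_2,\ldots$ of size $m_j^8$. Then $\norm{1_{B_1}z}_4\le m_j^2\norm z_\infty$ and $\norm{1_{B_{l+1}}z}_4\le m_j^{-4}\norm{1_{B_l}z}_{4/3}$. Summing the fourth powers of the latter inequalities gives \eqref{eq:lower}.

\subsection{The estimates}

A \emph{flat vector} of scale $j$ is a vector $m_j^{-5}1_F$ with $|F|=m_j^8$. Its norm comes almost entirely from its own scale.

\begin{lemma}\label{lem:flat}
Let $f$ be a flat vector of scale $j$. If $j\in J$, then $1\le\norm f_J\le1+4^{-j}$. If $j\notin J$, then $\norm f_J\le4^{-j}$.
\end{lemma}

\begin{proof}
We have $\norm f_{4/3}=m_j$ and $\norm f_4=m_j^{-3}$. The cell $(F,j)$ and \eqref{eq:upper} give $[f]_j=1$. For $i\ne j$, \eqref{eq:upper} gives $[f]_i\le4^{-|i^2-j^2|}\le4^{-i-j}$. Now apply \eqref{eq:scales}.
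\end{proof}

The sets $C_j$ prevent an infinite part of the basis from being moved boundedly to a disjoint part.

\begin{lemma}\label{lem:move}
Let $A\subset\NN$ be infinite, let $\pi:A\to\NN\setminus A$ be injective, and let $r,N\in\NN$. There is $z$ with finite support in $A$ such that
\[
\norm z_{\NN}\le N^{1/4}+1,
\qquad
\Bigl\|\sum_{n\in A}z_ne_{\pi(n)}\Bigr\|_{J_r}\ge N^{1/2}.
\]
\end{lemma}

\begin{proof}
Choose inductively $j_1<\cdots<j_N$ in $J_r$ and disjoint sets $F_i\subset A$ such that
\[
C_{j_i}=\pi(F_1\cup\cdots\cup F_{i-1}),\qquad|F_i|=m_{j_i}^8.
\]
Let $f^i$ be the flat vector of scale $j_i$ on $F_i$, and put $z=\sum_if^i$. The cells $(\pi(F_i),j_i)$ form a chain, which gives the second inequality.

Fix a family of chains as in \eqref{eq:norm}. The value of $z$ on a cell is at most the sum of the values of the $f^i$. By Lemma~\ref{lem:flat}, the values of $f^i$ on cells of scale different from $j_i$ form an array of norm at most $4^{-j_i}$. Together these arrays contribute at most $1$.

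It remains to consider the values of $f^i$ on cells of scale $j_i$. A cell followed in its chain by a cell of some scale $j_{i'}$ lies in $C_{j_{i'}}$, which is disjoint from $A$. Hence at most one of the remaining values in each chain is nonzero. Their array has norm at most $\bigl(\sum_i[f^i]_{j_i}^4\bigr)^{1/4}=N^{1/4}$.
\end{proof}

The last estimate treats vectors whose coordinates are all small.

\begin{lemma}\label{lem:spread}
Let $J$ be infinite, and suppose that $z^n\in Z_J$, $\norm{z^n}_J\le K$, and $\norm{z^n}_\infty\to0$. There is an infinite set $B\subset\NN$ such that
\[
\Bigl\|\sum_{n\in F}|z^n|\Bigr\|_J\le K|F|^{1/2}+2
\qquad(F\subset B\text{ finite}).
\]
\end{lemma}

\begin{proof}
Truncating $z^n$ with an error of at most $2^{-n}$ costs at most $1$, so we may assume that the supports are finite. By \eqref{eq:lower}, $\limsup_n\norm{z^n}_4\le Km_j^{-3}$ for every $j\in J$. Thus $\norm{z^n}_4\to0$. It follows from \eqref{eq:upper} that $[z^n]_j\to0$ for each fixed $j$, and that $\sum_j[z^n]_j<\infty$ for each fixed $n$. We can therefore choose $n_1<n_2<\cdots$ and pairwise disjoint finite sets $D_i\subset\NN$ with
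\[
\sum_{j\notin D_i}[z^{n_i}]_j\le2^{-i}.
\]
Put $B=\{n_1,n_2,\ldots\}$, and fix a family of chains with scales in $J$. The values of the $z^{n_i}$ on cells with scales outside $D_i$ contribute at most $1$ in total. The remaining arrays have disjoint supports in $\ell_4(\ell_2)$, and each has norm at most $K$. By the triangle inequality in $\ell_2(\ell_1)$, applied to the squares of their entries, a sum of $|F|$ of them has norm at most $K|F|^{1/2}$.
\end{proof}

\section{Counterexamples with unconditional bases}\label{sec:banach}

We now attach a Banach space to a sequence of systems, and show that its isomorphism class determines the systems up to a uniform constant.

\subsection{The spaces}

Fix pairwise disjoint finite nonempty sets $R_\tau\subset\NN$, $\tau\ge1$. Let $\bH=(H_\tau)$, where $H_\tau$ is a system over $R_\tau$. Let $X_\tau$ be the completion of the finitely supported sequences $x=(x_n)$ in $H_\tau$ under the norm
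\begin{equation}\label{eq:Xnorm}
\norm x=\Bigl(\sum_{r\in R_\tau}\bigl\|(|x_n|_r)_n\bigr\|_{J_r}^2\Bigr)^{1/2}.
\end{equation}
Define $X(\bH)$ to be the $\ell_2$-sum of the spaces $X_\tau$. The $n$th copy of $H_\tau$ in $X_\tau$ is called the \emph{fibre} $(\tau,n)$.

The weights are diagonal, so the unit vectors of all the fibres form a $1$-unconditional basis of $X(\bH)$. The definition also gives
\begin{equation}\label{eq:additive}
X(\bH\oplus\bH')\cong X(\bH)\oplus X(\bH'),
\end{equation}
where the sum of two sequences of systems is taken term by term.

The space $X(\bH)$ is superreflexive. To see this, let $Z$ be the $\ell_2$-sum of the real lattices $Z_{J_r}$. By \eqref{eq:lattice}, $Z$ satisfies an upper $4/3$-estimate and a lower $4$-estimate. Such a lattice is $p$-convex and $q$-concave whenever $1<p<4/3$ and $4<q<\infty$ \cite[Theorem~1.f.7]{LT}. By Minkowski's inequality, so is $Z(\ell_2)$. A lattice with these two properties has an equivalent uniformly convex norm \cite[Theorem~1.f.1]{LT}. Finally, multiplication by the weights embeds $X(\bH)$ isometrically, as a real space, in $Z(\ell_2)$.

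\begin{theorem}\label{thm:transfer}
The spaces $X(\bH)$ and $X(\bH')$ are isomorphic if and only if there is $L<\infty$ such that $H_\tau\approx_LH'_\tau$ for every $\tau$.
\end{theorem}

\subsection{Diagonal blocks of operators}

Write $X=X(\bH)$ and $X'=X(\bH')$. For a bounded operator $T:X\to X'$, let
\[
T^{\sigma\tau}_{pn}:H_\tau\longrightarrow H'_\sigma
\]
be its block from the fibre $(\tau,n)$ to the fibre $(\sigma,p)$.

We record two facts. For fixed $\tau$, all the norms on $H_\tau$ are equivalent. Hence there is $K_\tau$ such that
\begin{equation}\label{eq:equivalent}
K_\tau^{-1}\norm x\le\max_{r\in R_\tau}\bigl\|(|x_n|)_n\bigr\|_{J_r}\le K_\tau\norm x
\qquad(x\in X_\tau),
\end{equation}
and similarly for $X'_\tau$. Next, let $\Pi_1,\ldots,\Pi_N$ be the projections onto distinct fibres of one of the spaces, and let $y^1,\ldots,y^N$ be vectors in that space. If $\EE$ denotes the average over signs $\epsilon_i=\pm1$, then $\sum_i\Pi_iy^i=\EE(\sum_i\epsilon_i\Pi_i)(\sum_i\epsilon_iy^i)$. Unconditionality gives
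\begin{equation}\label{eq:signs}
\Bigl\|\sum_i\Pi_iy^i\Bigr\|\le\EE\Bigl\|\sum_i\epsilon_iy^i\Bigr\|.
\end{equation}

The constants $K_\tau$ need not be bounded. It is essential that they do not occur in the next estimate.

\begin{lemma}\label{lem:diagonal}
For every $\tau$, we have $\limsup_n\norm{T^{\tau\tau}_{nn}}_{R_\tau}\le\norm T$.
\end{lemma}

\begin{proof}
Otherwise there are $t>\norm T$, $r\in R_\tau$, an infinite set $A$, and vectors $\xi_n\in H_\tau$, $n\in A$, with $|\xi_n|_r=1$ and $|T^{\tau\tau}_{nn}\xi_n|_r\ge t$. Let $f$ be a flat vector of scale $j\in J_r$ supported in $A$. The sets $J_{r'}$, $r'\ne r$, do not contain $j$. By Lemma~\ref{lem:flat}, for every choice of signs the vector $(\epsilon_nf_n\xi_n)_n\in X_\tau$ has norm at most $1+K4^{-j}$, where $K$ does not depend on $j$. On the other hand, $(f_nT^{\tau\tau}_{nn}\xi_n)_n\in X'_\tau$ has norm at least $t$. Inequality \eqref{eq:signs} gives $t\le\norm T(1+K4^{-j})$, which is false for large $j\in J_r$.
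\end{proof}

\begin{lemma}\label{lem:offdiagonal}
For all $\sigma$ and $\tau$,
\[
\lim_{N\to\infty}\ \sup\bigl\{\norm{T^{\sigma\tau}_{pn}}:p,n\ge N,\ (\sigma,p)\ne(\tau,n)\bigr\}=0.
\]
\end{lemma}

\begin{proof}
If not, there are $\delta>0$ and pairs $(p_i,n_i)$ such that $(\sigma,p_i)\ne(\tau,n_i)$ and
\[
\max\{p_i,n_i\}<\min\{p_{i+1},n_{i+1}\},
\qquad\norm{T^{\sigma\tau}_{p_in_i}}>\delta.
\]
Choose unit vectors $\xi_i\in H_\tau$ with $|T^{\sigma\tau}_{p_in_i}\xi_i|>\delta$. Put $A=\{n_1,n_2,\ldots\}$ and $\pi(n_i)=p_i$, and fix $r\in R_\sigma$. Given $z$ with finite support in $A$, place $z_{n_i}\xi_i$ in the fibre $(\tau,n_i)$, and apply \eqref{eq:signs} to the images of these vectors under $T$ and the fibres $(\sigma,p_i)$. With \eqref{eq:equivalent}, this gives
\begin{equation}\label{eq:moved}
\Bigl\|\sum_{n\in A}z_ne_{\pi(n)}\Bigr\|_{J_r}
\le K\max_{r'\in R_\tau}\norm z_{J_{r'}},
\end{equation}
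where $K$ does not depend on $z$.

After passing to a subsequence, either $p_i\ne n_i$ for all $i$, or $p_i=n_i$ for all $i$. In the first case, $\pi(A)\cap A=\varnothing$, and \eqref{eq:moved} contradicts Lemma~\ref{lem:move}. In the second case, $\sigma\ne\tau$, so $r\notin R_\tau$. By Lemma~\ref{lem:flat}, a flat vector of large scale $j\in J_r$ then violates \eqref{eq:moved}.
\end{proof}

Lemma~\ref{lem:offdiagonal} controls single blocks. We next show that all the off-diagonal blocks together contribute little to the diagonal of a product.

\begin{proposition}\label{prop:multiplicative}
Let $T:X\to X'$ and $S:X'\to X$ be bounded. For every $\tau$,
\[
\lim_{n\to\infty}\norm{(ST)^{\tau\tau}_{nn}-S^{\tau\tau}_{nn}T^{\tau\tau}_{nn}}=0.
\]
\end{proposition}

\begin{proof}
For $y\in X'$, let $S_ny\in H_\tau$ be the component of $Sy$ in the fibre $(\tau,n)$. Call a sequence $(y^n)$ in $X'$ \emph{negligible} if $|S_ny^n|\to0$. Finite sums of negligible sequences are negligible.

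A sequence is negligible if every infinite subset of $\NN$ contains an infinite set $B$ such that, for some constant $K$,
\begin{equation}\label{eq:criterion}
\EE\Bigl\|\sum_{n\in F}\epsilon_ny^n\Bigr\|\le K|F|^{1/2}
\qquad(F\subset B\text{ finite}).
\end{equation}
Indeed, otherwise we could choose such a set $B$ with $|S_ny^n|\ge\delta>0$ on $B$. Take $r\in R_\tau$, $j\in J_r$, and $F\subset B$ with $|F|=m_j^8$. Lemma~\ref{lem:flat}, \eqref{eq:equivalent}, and \eqref{eq:signs} give
\[
\delta m_j^5\le K_\tau\norm S\,Km_j^4,
\]
which is false for large $j$.

This criterion shows that a bounded sequence $(y^n)$ is negligible in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=3pt]
\item All $y^n$ lie in a fixed finite sum of fibres. Such a sum is isomorphic to a Hilbert space, so \eqref{eq:criterion} holds.
\item All $y^n$ lie in a fixed $X'_\sigma$, and $\sup_p|y^n_p|\to0$. Apply Lemma~\ref{lem:spread} to the scalar sequences $(|y^n_p|)_p$, successively for $J=J_r$ with $r\in R_\sigma$, and use \eqref{eq:equivalent}.
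\item The components of $y^n$ in $X'_1,\ldots,X'_{k_n}$ vanish, where $k_n\to\infty$. Every subsequence then has a further subsequence that differs by summable errors from vectors supported on disjoint sets of summands. Since $X'$ is an $\ell_2$-sum, \eqref{eq:criterion} follows.
\end{enumerate}
We also need a diagonal argument. If $(y^{k,n})_n$ is negligible for every fixed $k$, then $(y^{k_n,n})_n$ is negligible for some sequence $k_n$ tending sufficiently slowly to infinity.

Now choose arbitrary unit vectors $\xi_n\in H_\tau$. Place $\xi_n$ in the fibre $(\tau,n)$, apply $T$, and delete the component in the fibre $(\tau,n)$ of $X'$. The resulting sequence $(y^n)$ is bounded, and
\[
S_ny^n=\bigl((ST)^{\tau\tau}_{nn}-S^{\tau\tau}_{nn}T^{\tau\tau}_{nn}\bigr)\xi_n.
\]
Since the $\xi_n$ are arbitrary, it suffices to prove that $(y^n)$ is negligible.

Fix $\sigma$, and consider the component of $y^n$ in $X'_\sigma$. By (i) and the diagonal argument, its part in the fibres $(\sigma,p)$ with $p\le k_n$ is negligible for some $k_n\to\infty$. By Lemma~\ref{lem:offdiagonal}, the remaining part satisfies (ii). Thus the component in each fixed $X'_\sigma$ is negligible. A second diagonal argument gives $k'_n\to\infty$ for which the sum of the components with $\sigma\le k'_n$ is negligible. The rest of $y^n$ is negligible by (iii).
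\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Suppose that $A_\tau:H_\tau\to H'_\tau$ witnesses $H_\tau\approx_LH'_\tau$ for every $\tau$. By \eqref{eq:Xnorm}, applying $A_\tau$ in every fibre $(\tau,n)$ gives an isomorphism of $X$ onto $X'$.

Conversely, let $T:X\to X'$ be an isomorphism, and put $S=T^{-1}$. Fix $\tau$, and write $A_n=T^{\tau\tau}_{nn}$ and $B_n=S^{\tau\tau}_{nn}$. Proposition~\ref{prop:multiplicative}, applied in both orders, shows that $B_nA_n$ and $A_nB_n$ tend to the identities in norm. Since $\tau$ is fixed, they also converge in $\norm{\,\cdot\,}_{R_\tau}$. Hence $A_n$ is invertible for large $n$, with $A_n^{-1}=(B_nA_n)^{-1}B_n$. Lemma~\ref{lem:diagonal} gives
\[
\limsup_n\norm{A_n}_{R_\tau}\le\norm T,
\qquad
\limsup_n\norm{A_n^{-1}}_{R_\tau}\le\norm S.
\]
Thus $H_\tau\approx_LH'_\tau$ with $L=1+\max\{\norm T,\norm S\}$, which does not depend on $\tau$.
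\end{proof}

\subsection{Realisation of abelian groups}

It remains to choose the sequences of systems. Write $\bH\approx\bH'$ when $H_\tau\approx_LH'_\tau$ for all $\tau$ with one constant $L$.

\begin{proposition}\label{prop:groups}
Let $G$ be an abelian group of cardinality at most $2^{\aleph_0}$. There are sets $R_\tau$ as above and sequences of systems $\bH^g$, $g\in G$, such that
\[
\bH^g\oplus\bH^{g'}\approx\bH^{g+g'},
\qquad\text{and}\qquad
\bH^g\approx\bH^{g'}\ \Longrightarrow\ g=g'.
\]
All the weights may be taken to be at most one.
\end{proposition}

\begin{proof}
For each $\tau$, apply Theorem~\ref{thm:systems} with $k=(2\tau)!$ and $L=\tau$. We obtain systems $H_{\tau,s}$ over sets $R_\tau$, which we may identify with disjoint subsets of $\NN$. Dividing all weights of the finitely many systems at stage $\tau$ by one constant does not change the norms $\norm A_{R_\tau}$. We may thus assume that the weights are at most one.

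Let $\mathcal G=\prod_\tau\ZZ/(2\tau)!\ZZ$, and let $\mathcal G_0$ be the subgroup of finitely supported elements. For $s\in\mathcal G$, put $\bH^s=(H_{\tau,s_\tau})_\tau$. Then $\bH^s\oplus\bH^t\approx\bH^{s+t}$. If $s-t\in\mathcal G_0$, then $\bH^s\approx\bH^t$, because any two systems over $R_\tau$ are related by some finite constant. Conversely, if $\bH^s\approx\bH^t$ with constant $L$, then $s_\tau=t_\tau$ for all $\tau\ge L$. It therefore suffices to embed $G$ in $\mathcal G/\mathcal G_0$ and choose representatives.

For $q\in\QQ$, the numbers $\tau!\,q$ and $(2\tau)!\,q$ are integers when $\tau$ is large. Reducing them modulo $(2\tau)!$ defines homomorphisms from $\QQ$ and from $\QQ/\ZZ$, respectively, into $\mathcal G/\mathcal G_0$. In both cases, the image of a nonzero element has nonzero coordinates for all large $\tau$. Take $2^{\aleph_0}$ infinite subsets of $\NN$ with pairwise finite intersections. Multiplying the two homomorphisms by the indicator functions of distinct members of this family embeds the direct sum of $2^{\aleph_0}$ copies of $\QQ\oplus\QQ/\ZZ$ in $\mathcal G/\mathcal G_0$. This direct sum contains $G$. Indeed, $G$ embeds in a divisible group of cardinality at most $2^{\aleph_0}$, and every divisible group is a direct sum of copies of $\QQ$ and of Pr\"ufer groups \cite[\S\S23--24]{Fuchs}.
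\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:cube} and~\ref{thm:groups}]
Put $X_g=X(\bH^g)$. These spaces are superreflexive and have $1$-unconditional bases. Proposition~\ref{prop:groups}, Theorem~\ref{thm:transfer}, and \eqref{eq:additive} give Theorem~\ref{thm:groups}. For Theorem~\ref{thm:cube}, take $G=\ZZ/k\ZZ$ and let $X=X_g$ for a generator $g$. Then $X^n\cong X_{ng}$ for every $n\ge1$.
\end{proof}

\section{Orthogonal sums of weighted shifts}\label{sec:shifts}

We return to similarity, and take the scalars to be complex. The place of Theorem~\ref{thm:transfer} is taken by the triangular form of an intertwiner between weighted shifts, which is standard; compare \cite{Lambert,Shields}.

\begin{proof}[Proof of Theorem~\ref{thm:shifts}]
We use the systems of Proposition~\ref{prop:groups}, with weights at most one. Choose a sequence $(r_j)$ in $\bigcup_\tau R_\tau$ that takes every value infinitely often, and fix $1/4\le t_1<t_2<\cdots<1$. There are numbers $0<c_j\le2^{-j}$ and positive integers $p_j$ such that
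\begin{equation}\label{eq:dominant}
\sum_{i\ne j}c_it_i^{p_j}\le2^{1-j}c_jt_j^{p_j}\qquad(j\ge1).
\end{equation}
To obtain them inductively, first choose $c_j$ so that also $c_j\le2^{-j}c_it_i^{p_i}$ for all $i<j$. Then choose $p_j$ so large that $\sum_{i<j}c_it_i^{p_j}\le2^{-j}c_jt_j^{p_j}$.

Let $\bH=(\ell_2(I_\tau))_\tau$ be a sequence of systems with weights at most one. Let $I$ be the disjoint union of the sets $I_\tau$, and extend each $w_r$, $r\in R_\tau$, by zero outside $I_\tau$. For $i\in I$ and $n\ge0$, define $\beta_n(i)>0$ by
\[
\beta_n(i)^2=\sum_jc_jt_j^nw_{r_j}(i)^2.
\]
Let $S_i$ be the unilateral shift with weights $\beta_{n+1}(i)/\beta_n(i)$. These weights lie in $[1/2,1]$. Consider the rotation-invariant measure that gives mass $c_jw_{r_j}(i)^2$ to the circle of radius $\sqrt{t_j}$, for each $j$. The shift $S_i$ is unitarily equivalent to multiplication by $z$ on the closure of the polynomials in the $L^2$ space of this measure. Hence it is subnormal. Put $T(\bH)=\bigoplus_{i\in I}S_i$, so that $T(\bH\oplus\bH')=T(\bH)\oplus T(\bH')$.

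We claim that
\begin{equation}\label{eq:shifttransfer}
T(\bH)\sim T(\bH')\quad\Longleftrightarrow\quad\bH\approx\bH'.
\end{equation}
Let $V_n$ be the Hilbert space of functions $\xi$ on $I$ for which
\begin{equation}\label{eq:Vn}
\norm\xi_{V_n}^2=|\beta_n\xi|^2=\sum_jc_jt_j^n|\xi|_{r_j}^2
\end{equation}
is finite. These spaces coincide as vector spaces and have equivalent norms. They contain every $H_\tau$, and the restriction of any of their elements to $I_\tau$ lies in $H_\tau$. Up to unitary equivalence, $T(\bH)$ acts on $\bigoplus_{n\ge0}V_n$ by
\[
(\xi_0,\xi_1,\ldots)\longmapsto(0,\xi_0,\xi_1,\ldots).
\]
If operators $A_\tau$ witness $\bH\approx\bH'$ with constant $L$, then \eqref{eq:Vn} shows that $\bigoplus_\tau A_\tau:V_n\to V'_n$ and its inverse have norm at most $L$ for every $n$. Applying this map in each coordinate gives a similarity.

Conversely, suppose that $YT(\bH)=T(\bH')Y$, with $Y$ bounded. Comparing entries gives $Y_{0,n+1}=0$ and $Y_{p+1,n+1}=Y_{pn}$. Thus $Y$ is lower triangular, and all its diagonal entries are the same linear map $A$. This map has norm at most $\norm Y$ from $V_n$ to $V'_n$ for every $n$. For $\xi\in H_\tau$, take $n=p_j$ and use \eqref{eq:dominant} and \eqref{eq:Vn} to obtain
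\[
|A\xi|_{r_j}^2\le\norm Y^2\bigl(|\xi|_{r_j}^2+2^{1-j}|\xi|^2\bigr).
\]
Each $r$ occurs infinitely often, so $|A\xi|_r\le\norm Y\,|\xi|_r$ for all $r$. The inequalities with $r\notin R_\tau$ show that $A\xi$ is supported in $I'_\tau$. Hence $A$ restricts to a map $A_\tau:H_\tau\to H'_\tau$ with $\norm{A_\tau}_{R_\tau}\le\norm Y$. If $Y$ is invertible, the same argument applies to $Y^{-1}$, whose diagonal entry is $A^{-1}$. This proves \eqref{eq:shifttransfer}.

By Proposition~\ref{prop:groups}, the operators $T_g=T(\bH^g)$ are pairwise nonsimilar and satisfy $T_g\oplus T_{g'}\sim T_{g+g'}$. Finally, consider the orthogonal projections onto sums of the summands $S_i$. An idempotent that commutes with $T_g$ and with all these projections is a direct sum of idempotents commuting with the individual shifts. By the triangular form above, the commutant of $S_i$ embeds in the ring of formal power series, whose only idempotents are $0$ and $1$. The idempotent is therefore one of the given projections, so they form a maximal abelian family of idempotents in the commutant.
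\end{proof}

\end{document}
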